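\documentclass[oneside,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\newcommand{\mn}{\mathfrak n}
\newcommand{\mz}{\mathfrak z}
\newcommand{\mv}{\mathfrak v}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lm}[teo]{Lemma}
\newtheorem{defi}[teo]{Definition}
\theoremstyle{definition}
\newtheorem{ex}[teo]{Example}
\newtheorem{remark}[teo]{Remark}

\begin{document}

\title[Conjugacy rigidity among all metrics]{Conjugacy rigidity of $2$-step nilmanifolds with short fibres among all Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study arbitrary closed Riemannian manifolds whose geodesic flow is $C^1$-conjugate to that of a compact $2$-step nilmanifold. We show that such a manifold is isometric to the nilmanifold, provided the central torus fibres of the latter are short in an explicit sense. This condition holds for the standard Heisenberg manifolds, for a non-empty open set of left-invariant metrics on every compact $2$-step nilmanifold, and for a finite quotient of any given one. The main step is a sharp volume inequality whose equality case produces Killing vector fields.
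\end{abstract}

\maketitle

\section{Introduction}

A closed Riemannian manifold is conjugacy rigid if every closed Riemannian manifold with the same geodesic flow, up to a time-preserving diffeomorphism of unit tangent bundles, is isometric to it. Round spheres are not rigid, because of Zoll metrics \cite{Be}. The classical rigid examples include flat tori \cite{BI}, surfaces of non-positive curvature \cite{Cr,Ot}, negatively curved locally symmetric spaces \cite{BCG}, and manifolds carrying a parallel vector field \cite{CK}.

Compact nilmanifolds are a natural next case. They are aspherical and locally homogeneous, but unless they are flat they have conjugate points and curvature of both signs. P.~Eberlein \cite{EB} began the study of their conjugacies in the $2$-step case. C.~Gordon and Y.~Mao \cite{GM} proved rigidity for generic $2$-step nilmanifolds and for several special families, to which H.-R.~Fana\"\i\ \cite{Fa} added another. Gordon, Mao and D.~Schueth \cite{GMS} treated all symplectic conjugacies. In each of these works \emph{both} manifolds are assumed to be nilmanifolds. To our knowledge, no nilmanifold without Euclidean factor was known to be rigid among all Riemannian manifolds, not even the standard $3$-dimensional Heisenberg manifold.

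Our main result, Theorem \ref{main}, gives such rigidity for every $2$-step nilpotent Lie group admitting a lattice. Let $M=\Gamma\backslash N$ be a compact $2$-step nilmanifold. We say that it has short fibres if the lattice $\log(\Gamma\cap[N,N])$ has a basis $z_1,\dots,z_m$ such that $\la z_i,[x,y]\ra<\pi$ for all $i$ and all unit vectors $x,y$. We prove that \emph{if $M$ has short fibres, then every closed Riemannian manifold $M^*$ whose geodesic flow is $C^1$-conjugate to that of $M$ is isometric to $M$.} Nothing is assumed about the topology, the curvature or the symmetries of $M^*$. The hypothesis on $M$ can always be achieved by shrinking the fibres or by passing to a finite quotient. We do not know whether it can be dropped.

The plan of the proof has a parallel in the work of V.~del Barco and A.~Moroianu on Killing forms \cite{dBM}. They exploit a conservation law along the geodesics of a $2$-step nilpotent group by splitting it into a horizontal, a central and a mixed equation. Each of these becomes linear algebra for the skew-symmetric maps $j(z)$ which encode the bracket. A conjugacy is a non-linear conservation law, and we split it in the same way. The central equation gives $\vol(M^*)\geq\vol(M)$, and the equality case provides $m$ commuting Killing fields on $M^*$. The horizontal equation then shows that their orbit space is a flat torus and that the connection has constant curvature. The mixed equation removes the last ambiguity in the connection.

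Two ideas are borrowed. Comparing volumes through the Jacobi fields of a distinguished family of geodesics is the method of C.~Croke and B.~Kleiner \cite{CK} for parallel vector fields. Our family is twisted, and Minkowski's determinant inequality has to be replaced by the non-commutative version in Lemma \ref{matrix}. The averaging argument in Proposition \ref{base} is that of D.~Burago and S.~Ivanov \cite{BI}.

\section{Preliminaries: geodesics of $2$-step nilmanifolds}

This section fixes the notation and records the geodesic equation and its linearization. We refer to \cite{EB} and \cite[Section 2]{dBM} for the geometry, and to \cite[Chapter II]{Ra} for lattices.

Let $N$ be a simply connected, non-abelian, $2$-step nilpotent Lie group with Lie algebra $\mn$ and left-invariant metric $g=\la\cdot,\cdot\ra$. We denote by $\mz:=[\mn,\mn]$ the commutator, which may be smaller than the center, and put $\mv:=\mz^\perp$, $n:=\dim\mv\geq2$ and $m:=\dim\mz$. For $z\in\mz$ the formula
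\[\la j(z)y,y'\ra=\la z,[y,y']\ra,\qquad y,y'\in\mn,\]
defines a skew-symmetric map $j(z)$ which vanishes on $\mz$ and preserves $\mv$.

Let $\Gamma$ be a lattice in $N$ and $M:=\Gamma\backslash N$. Then $\Gamma_0:=\Gamma\cap\exp\mz$ is a lattice in $\exp\mz$, and $\Gamma$ projects to a lattice $\Lambda$ in $\mv$. The torus $T:=\exp\mz/\Gamma_0$ acts freely on $M$, with quotient $\mv/\Lambda$.

\begin{defi}\label{short}
The nilmanifold $(M,g)$ has \emph{short fibres} if the lattice $\log\Gamma_0$ has a basis $z_1,\dots,z_m$ with $\|j(z_i)\|<\pi$ for every $i$, where $\|\cdot\|$ is the operator norm.
\end{defi}

Tangent vectors are identified with elements of $\mn$ by left translation. Thus $SM=M\times S(\mn)$, where $S(\cdot)$ denotes the unit sphere. The curve $c=\exp(x+z)$, with $x\in\mv$ and $z\in\mz$, has velocity $u=X+Z$, where $X=x'$ and $Z=z'-\frac12[x,x']$. It is a geodesic if and only if
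\begin{equation}\label{geo}
X'=j(Z)X,\qquad Z'=0.
\end{equation}

We write a tangent vector to $SM$ at $(p,u)$ as $(y,k)$, where $y\in\mn$ is the variation of $p$ and $k\perp u$ is the variation of $u$. The contact form is $\alpha(y,k)=\la u,y\ra$, and $\omega:={\rm d}\alpha$ is given by
\begin{equation}\label{omega}
\omega((y_1,k_1),(y_2,k_2))=\la k_1,y_2\ra-\la k_2,y_1\ra-\la j(Z)y_1,y_2\ra.
\end{equation}
Along the linearized flow we have $y'=k+[y,u]$. If $y=a+b$ and $k=\xi+\zeta$ with $a,\xi\in\mv$ and $b,\zeta\in\mz$, the linearized flow is therefore
\begin{equation}\label{lin}
a'=\xi,\qquad b'=\zeta+[a,X],\qquad \xi'=j(Z)\xi+j(\zeta)X,\qquad\zeta'=0.
\end{equation}

\begin{lm}\label{minimal}
If $z\in\mz$ and $\|j(z)\|\leq2\pi$, then $d(e,\exp z)=|z|$.
\end{lm}

\begin{proof}
Assume $L:=|z|>0$. The curve $\exp(tz)$ shows that $d(e,\exp z)\leq L$. Let $c:[0,L]\to N$ be a curve of constant speed from $e$ to $\exp z$, with velocity $X+Z$. Its projection $x$ to $\mv$ is closed, and
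\[L=\frac1L\int_0^L\la z,Z\ra\,dt+\frac1{2L}\int_0^L\la j(z)x,x'\ra\,dt.\]
The first term is at most $\frac12\int(1+|Z|^2)$. By Wirtinger's inequality the second is at most $\frac{\|j(z)\|}{4\pi}\int|X|^2\leq\frac12\int|X|^2$. Hence the speed of $c$ is at least $1$.
\end{proof}

\section{Conjugacies of geodesic flows}

In this section we introduce conjugacies and study their failure to preserve the symplectic form. This failure is measured by a flow-invariant $1$-form, which we analyse along the central directions.

\begin{defi}
A \emph{$C^1$-conjugacy} between closed Riemannian manifolds $M$ and $M^*$ is a $C^1$-diffeomorphism $F:SM\to SM^*$ which intertwines the time $t$ maps of the geodesic flows for all $t\in\R$.
\end{defi}

\begin{teo}[Croke--Kleiner \cite{CK}]\label{volume}
Closed Riemannian manifolds with $C^1$-conjugate geodesic flows have the same volume.
\end{teo}

From now on $(M,g)$ has short fibres, with basis $z_1,\dots,z_m$, and $F$ is a $C^1$-conjugacy from $(M,g)$ to a closed Riemannian manifold $(M^*,g^*)$. Both manifolds have dimension $n+m\geq3$, so $F$ identifies $\pi_1(M^*)$ with $\Gamma$. It lifts to a $\Gamma$-equivariant conjugacy from $SN$ to the unit tangent bundle of the universal cover $N^*$ of $M^*$. We denote by $c^*$ the geodesic of $N^*$ corresponding to a geodesic $c$ of $N$.

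\begin{lm}\label{displ}
For $\gamma\in\Gamma_0$ and every $o\in N^*$ we have $d^*(o,\gamma o)\geq d(e,\gamma)$.
\end{lm}

\begin{proof}
Let $\gamma\neq e$. Since $\gamma$ is central, its displacement function is $\Gamma$-invariant and attains its minimum $L>0$. A minimizing segment from a minimum point to its image extends to a geodesic $c^*$ with $c^*(t+L)=\gamma c^*(t)$. Then $c(L)=\gamma c(0)$, and so $L\geq d(c(0),\gamma c(0))=d(e,\gamma)$.
\end{proof}

Let $\alpha^*$ be the contact form of $SM^*$ and put
\[\beta:=F^*\alpha^*-\alpha,\qquad\omega_1:=F^*{\rm d}\alpha^*.\]
These forms are continuous and flow-invariant. Approximating $F$ in the $C^1$-topology by smooth maps, we see that ${\rm d}\beta=\omega_1-\omega$ holds on every submanifold of $SM$, both in the sense of distributions and in the sense of Stokes' formula.

Since $\beta$ vanishes on the generator of the flow, it is $\omega$-dual to a unique continuous, flow-invariant section of $\ker\alpha$. For the rest of this section $a,b,\xi,\zeta$ denote the components of this section. They are continuous, hence bounded, functions on $SM$ which solve \eqref{lin} along every orbit. By \eqref{omega},
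\begin{equation}\label{beta}
\beta(y,k)=\la\xi+\zeta-j(Z)a,y\ra-\la k,a+b\ra.
\end{equation}

\begin{lm}\label{equil}
Let $u=X+Z$ be a unit vector with $j(Z)X=0$. On the invariant set $M\times\{u\}$ we have $\zeta=0$ and $\xi\perp\ker j(Z)$. In particular, $\beta(y,0)=0$ and $\la a,y\ra'=0$ for all $y\in\ker j(Z)$.
\end{lm}

\begin{proof}
Fix an orbit. The time average of $\xi=a'$ is zero, so averaging the equation for $\xi'$ gives $j(\zeta)X=0$. Then
\[\la\zeta,b\ra'=|\zeta|^2-\la a,j(\zeta)X\ra=|\zeta|^2,\]
and $\zeta=0$ because $b$ is bounded. Now $\xi'=j(Z)\xi$. The component of $\xi$ in $\ker j(Z)$ is thus constant with zero average.
\end{proof}

\begin{lm}\label{Tinv}
On $M\times S(\mz)$ the functions $a$ and $b$ are $T$-invariant, and $\xi=0$.
\end{lm}

\begin{proof}
On $M\times\{Z\}$ the flow is the translation by $\exp(tZ)$, and \eqref{lin} reads $a'=\xi$, $b'=0$, $\xi'=j(Z)\xi$. Let $\lambda\neq0$ be a linear form on $\mz$ with $\lambda(\log\Gamma_0)\subset2\pi\mathbb Z$. The corresponding Fourier coefficients along $T$ satisfy
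\[{\rm i}\lambda(Z)a_\lambda=\xi_\lambda,\qquad\lambda(Z)b_\lambda=0,\qquad({\rm i}\lambda(Z)-j(Z))\xi_\lambda=0.\]
For some index $i$ we have $|\lambda(z_i)|\geq2\pi>\|j(z_i)\|$. Hence the homogeneous polynomial $\lambda(Z)\det({\rm i}\lambda(Z)-j(Z))$ is not identically zero. So $a_\lambda$ and $b_\lambda$ vanish for a dense set of $Z$, and by continuity for all $Z$. This proves the invariance, and then $\xi=a'=0$.
\end{proof}

Fix $Z\in S(\mz)$ and put
\[J:=j(Z),\qquad W:=Z^\perp\subset\mn,\qquad K:=W\cap\ker J,\qquad R:={\rm Im}\,J.\]
We have orthogonal decompositions $W=K\oplus R$ and $K=K_\mv\oplus K_\mz$, where $K_\mv:=K\cap\mv$ and $K_\mz:=K\cap\mz$. For $p\in M$ define a skew-symmetric endomorphism $\sigma=\sigma(p)$ of $W$ by
\[\la\sigma y_1,y_2\ra:=-\omega_1((y_1,0),(y_2,0))\quad\text{at the point }(p,Z).\]
Let $\sigma_R$ and $J_R$ be the compressions of $\sigma$ and $J$ to $R$. The quotient of Pfaffians $\rho:=\Pf\sigma_R/\Pf J_R$ is a continuous flow-invariant function on $M\times\{Z\}$.

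\begin{pro}\label{sympl}
With this notation:
\begin{enumerate}
\item at each point $(p,Z)$, the bilinear form $(k,y)\mapsto\omega_1((0,k),(y,0))$ on $K$ has determinant $1$ in an orthonormal basis;
\item $\int_M\rho=\vol(M)$.
\end{enumerate}
\end{pro}

\begin{proof}
(1) It is enough to show that the form equals $\la k,y\ra$ in the three cases
\[k,y\in K_\mz,\qquad k\in K_\mv,\ y\in K_\mz,\qquad k,y\in K_\mv,\]
since its matrix is then block triangular with identity diagonal blocks. Let $k,y$ be unit vectors as in one of these cases.

We claim that the function $f:=\la k,a+b\ra$ on $M\times\{Z\}$ is invariant under right translation by $\exp(sy)$. For $y\in\mz$ this is Lemma \ref{Tinv}. For $k,y\in K_\mv$, Lemma \ref{equil} shows that $\la k,a\ra$ is flow-invariant on $M\times\{\cos\varepsilon\,Z+\sin\varepsilon\,y\}$. There the flow at time $s/\sin\varepsilon$ is the right translation by $\exp(sy)$ composed with an element of $T$. Let $\varepsilon\to0$ along a sequence for which these elements converge. The claim then follows from Lemma \ref{Tinv}.

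Now apply Stokes' formula to the rectangle
\[(s',\varepsilon')\mapsto(p\exp(s'y),\ \cos\varepsilon'\,Z+\sin\varepsilon'\,k),\qquad 0\leq s'\leq s,\quad0\leq\varepsilon'\leq\varepsilon.\]
By Lemma \ref{equil}, $\beta$ vanishes along the two sides tangent to $(y,0)$. By \eqref{beta}, the other two sides contribute $\pm\varepsilon(f(p\exp(sy))-f(p))+o(\varepsilon)=o(\varepsilon)$. Dividing by $\varepsilon$, letting $\varepsilon\to0$ and differentiating in $s$, we get $(\omega_1-\omega)((0,k),(y,0))=0$. We conclude by \eqref{omega}.

(2) By Lemmas \ref{equil} and \ref{Tinv}, the restriction of $\beta$ to $M\times\{Z\}$ is the pull-back of the continuous $1$-form $\beta_0:=-\la Ja,{\rm d}x\ra$ on the torus $\mv/\Lambda$. Hence, as a $2$-form, $\sigma$ is the pull-back of $J-{\rm d}\beta_0$, and ${\rm d}\beta_0$ is continuous. Let $\dim R=2l$, and let $\upsilon$ be the volume form of $K_\mv$, viewed as a constant form on the torus. Then
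\[(J-{\rm d}\beta_0)^l\wedge\upsilon=\rho\,J^l\wedge\upsilon.\]
The left hand side has the same integral as $J^l\wedge\upsilon$, as one sees by mollifying $\beta_0$ and using Stokes' formula. So the mean value of $\rho$ is $1$.
\end{proof}

\section{Killing vector fields on manifolds conjugate to a nilmanifold}

In this section we compare the volumes of $M$ and $M^*$ along the images of the short central geodesics. The equality case will show that these images are the orbits of Killing vector fields.

We start with an inequality for linear differential equations. Its proof uses the Cayley transform, as in Krein's theory of positive Hamiltonian systems. Let $\chi(\lambda):=(\lambda-1)/\log\lambda$, with the principal logarithm and $\chi(1)=1$. This function is holomorphic and nowhere zero on $\mathbb C\setminus(-\infty,0]$.

\begin{lm}\label{matrix}
Let $W$ be a Euclidean space of dimension $r$, let $\sigma$ be a skew-symmetric endomorphism of $W$, and let $P(t)$, $0\leq t\leq\ell$, be a smooth path of positive definite symmetric endomorphisms. Define $\Phi,\Psi$ by
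\begin{equation}\label{system}
\Psi'=P\Phi,\qquad\Phi=I+\sigma\Psi,\qquad\Psi(0)=0.
\end{equation}
Assume that $-1$ is never an eigenvalue of $\Phi(t)$. Then $S:=\Psi\,\chi(\Phi)^{-1}$ is well defined, symmetric and positive definite for $t>0$, and
\[\int_0^\ell(\det P)^{1/r}dt\leq(\det S(\ell))^{1/r}.\]
If equality holds, all the $P(t)$ are proportional.
\end{lm}

\begin{proof}
Since $\Phi'=\sigma P\Phi$, the map $\Phi$ is invertible. Put $C:=\Psi(I+\Phi)^{-1}$. Then $\sigma C=(\Phi-I)(\Phi+I)^{-1}$ and $I+\sigma C=2\Phi(I+\Phi)^{-1}$, so
\[C'=\tfrac12(I-C\sigma)P(I+\sigma C),\qquad C(0)=0.\]
The transpose of $C$ solves the same equation, so $C$ is symmetric. Then $C'$ is positive definite, and so is $C$ for $t>0$. Consequently $\sigma C$ is conjugate to the skew-symmetric map $D:=C^{1/2}\sigma C^{1/2}$, and the spectrum of $\Phi$ lies on the unit circle. Substituting $\Phi=(I+\sigma C)(I-\sigma C)^{-1}$ gives
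\[S=2\,C^{1/2}\varphi(D)\,C^{1/2},\qquad\varphi(x):=\operatorname{artanh}(x)/x.\]
The function $\varphi$ is even and is positive on the imaginary axis. So $S$ is symmetric and positive definite.

We use $\sigma=(\Phi-I)\Psi^{-1}$ and the identity $\lambda-\lambda(\lambda-1)\chi'(\lambda)/\chi(\lambda)=\chi(\lambda)$ to compute, for $t>0$,
\begin{align*}
(\log\det S)'&=\tr(\Psi^{-1}P\Phi)-\tr\big((\chi'/\chi)(\Phi)\,\sigma P\Phi\big)\\
&=\tr\big(\chi(\Phi)\Psi^{-1}P\big)=\tr(S^{-1}P).
\end{align*}
By the inequality of arithmetic and geometric means, the last term is at least $r(\det P/\det S)^{1/r}$. Thus $((\det S)^{1/r})'\geq(\det P)^{1/r}$. Since $S(0)=0$, the inequality follows.

In the equality case $P=\mu S$ on $(0,\ell]$ for a positive function $\mu$. Then $\Psi$ solves the differential equation
\[\Psi'=\mu\,\Psi\,\chi(I+\sigma\Psi)^{-1}(I+\sigma\Psi).\]
Fix $t_0>0$ and put $S_1(t):=\exp(\int_{t_0}^t\mu)\,S(t_0)$. Near $t_0$, the path $S_1\chi(e^{\sigma S_1})=\sum_{k\geq0}S_1(\sigma S_1)^k/(k+1)!$ solves the same equation, with the same value at $t_0$. Hence $S=S_1$ near $t_0$. So $S'=\mu S$ on $(0,\ell]$, and all the $P(t)$ are proportional.
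\end{proof}

Let now $z$ be one of the vectors $z_i$, and put $\ell:=|z|$, $Z:=z/\ell$ and $\gamma:=\exp z$. We keep the notation $J,W,K,R,\sigma,\rho$ of the previous section, and note that $\ell\|J\|<\pi$. Define
\[h:M\to M^*,\qquad h(p):=\text{the base point of }F(p,Z).\]
The curves $t\mapsto h(p\exp(tZ))$ are closed unit speed geodesics of period $\ell$ in the class $\gamma$. Lemmas \ref{minimal} and \ref{displ}, applied to $2z$ and $\gamma^2$, give the following property:
\begin{equation}\label{double}
\begin{gathered}\text{each of these geodesics, traversed twice,}\\ \text{has least length in its free homotopy class.}\end{gathered}
\end{equation}
In particular, their lifts to $N^*$ minimize on every interval of length $2\ell$.

\begin{lm}\label{diffeo}
The map $h$ is a $C^1$-diffeomorphism.
\end{lm}

\begin{proof}
For $0\neq y\in\mn$, the field $t\mapsto{\rm d}h_{p\exp(tZ)}(y)$ is an $\ell$-periodic Jacobi field. It is not identically zero, because ${\rm d}F(y,0)\neq0$. If it vanished at $t=0$, there would be a conjugate point in the middle of a minimizing segment of length $2\ell$. So $h$ is a local diffeomorphism of closed manifolds. It induces an isomorphism of fundamental groups, hence it is a diffeomorphism.
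\end{proof}

Fix $p\in M$. For $y\in W$, let $Y(t)y$ be the component of ${\rm d}h_{p\exp(tZ)}(y)$ normal to the geodesic. Then $Y(t)$ is an isomorphism from $W$ to the normal space, and each $Y(t)y$ is a periodic Jacobi field. Put $G:=Y^{\sf T}Y$ and $P:=G^{-1}$. As ${\rm d}h(Z)$ is the unit tangent vector of the geodesic,
\begin{equation}\label{jac}
|\det{\rm d}h|=\sqrt{\det G}.
\end{equation}

On Jacobi fields, ${\rm d}\alpha^*$ is the Wronskian $g^*(E_1',E_2)-g^*(E_2',E_1)$. It follows that $\sigma=Y'^{\sf T}Y-Y^{\sf T}Y'$. If $E=Yy(t)$ is any normal vector field and $y_2\in W$, then
\begin{equation}\label{wronski}
g^*(E',Yy_2)-g^*(Y'y_2,E)=\la Gy'-\sigma y,y_2\ra.
\end{equation}
Differentiating, we see that $E$ is a Jacobi field if and only if $Gy'-\sigma y$ is constant. We also see that the index form on periodic fields is $\int\la Gy'-\sigma y,y'\ra\,dt$. With $k:=Gy'$, the Jacobi equation becomes $y'=Pk$, $k'=\sigma Pk$. Its solution is
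\[(y,k)\mapsto(y+\Psi(t)k,\ \Phi(t)k),\]
with $\Phi,\Psi$ as in \eqref{system}. By \eqref{lin}, the corresponding objects for $M$ at time $\ell$ are
\[\Phi_0=e^{\ell J},\qquad\Psi_0=\int_0^\ell e^{tJ}dt=\ell\,\chi(\Phi_0).\]

\begin{lm}\label{return}
The map $\Phi(\ell)$ is conjugate to $\Phi_0$, the number $\rho$ is non-zero, and $\det\Psi(\ell)=\rho^{-2}\det\Psi_0$.
\end{lm}

\begin{proof}
Write $\Phi,\Psi$ for the values at $\ell$. Modulo the generators of the flows, the differential of $F$ at $(p,Z)$ has the form
\[(y,k)\mapsto(y+Qk,\ Lk),\qquad y,k\in W,\]
with $L$ invertible. It intertwines the two return maps, so $\Phi L=L\Phi_0$ and $\Psi L+Q=\Psi_0+Q\Phi_0$. Using $\Phi_0=I+J\Psi_0$, $\Phi=I+\sigma\Psi$ and the invertibility of $\Psi_0$, we obtain
\begin{equation}\label{LQ}
\Psi L=(I+QJ)\Psi_0,\qquad\sigma(I+QJ)=LJ.
\end{equation}
The second equation shows that $\sigma$ vanishes on $K$. Being skew-symmetric, $\sigma$ takes values in $R$, and therefore $L$ preserves $R$. For $k,y\in K$, \eqref{wronski} gives
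\[\omega_1((0,k),(y,0))=\la Lk-\sigma Qk,y\ra=\la Lk,y\ra.\]
So $\det L=\det(L|_R)$, by Proposition \ref{sympl}(1). The map $I+QJ$ is the identity on $K$, so it has the same determinant as its compression to $R$. Restricting the second equation in \eqref{LQ} to $R$ now gives
\[\det\sigma_R\,\det(I+QJ)=\det L\,\det J_R\neq0.\]
Since $\det\sigma_R/\det J_R=\rho^2$, the result follows from the first equation in \eqref{LQ}.
\end{proof}

\begin{lm}\label{nominus}
For $0\leq t\leq\ell$, the number $-1$ is not an eigenvalue of $\Phi(t)$.
\end{lm}

\begin{proof}
Suppose that $\Phi(t_0)k=-k$ with $k\neq0$. Then $0<t_0<\ell$, by Lemma \ref{return} and because $\ell\|J\|<\pi$. On $[0,t_0]$ put
\[y(t):=\Psi(t)k-\tfrac12\Psi(t_0)k.\]
Then $y(t_0)=-y(0)$ and $Gy'-\sigma y=k+\frac12(\Phi(t_0)-I)k=0$. Extend $y$ by a constant to $[t_0,\ell]$, and then to $\R$ by $y(t+\ell)=-y(t)$. This gives a continuous, piecewise smooth, $2\ell$-periodic field on which the index form vanishes. By \eqref{double}, the index form is non-negative on $2\ell$-periodic fields. So $y$ must be a smooth Jacobi field. But $y'$ jumps at $t_0$ from $-P(t_0)k\neq0$ to $0$.
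\end{proof}

\begin{pro}\label{killing}
The vector field $V:={\rm d}h(Z)$ is a smooth unit Killing field on $M^*$.
\end{pro}

\begin{proof}
By Lemma \ref{nominus}, we can apply Lemma \ref{matrix} along each orbit, with $r=n+m-1$. Lemma \ref{return} gives $\det S(\ell)=\ell^r\rho^{-2}$. Together with Jensen's inequality, this yields
\begin{equation}\label{orbit}
\frac1\ell\int_0^\ell\sqrt{\det G}\,dt\geq\Big(\frac1\ell\int_0^\ell(\det P)^{1/r}dt\Big)^{-r/2}\geq|\rho|.
\end{equation}
We integrate over $M$ and use Lemma \ref{diffeo}, \eqref{jac} and Proposition \ref{sympl}(2):
\[\vol(M^*)\geq\int_M|\rho|\geq\vol(M).\]
The two volumes are equal by Theorem \ref{volume}. All terms in \eqref{orbit} depend continuously on $p$, so equality holds there along every orbit. The first equality says that $\det P$ is constant, and the second that the $P(t)$ are proportional. Hence $G$ is constant along every orbit.

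The metric $h^*g^*$ is the sum of $G$ and of the square of the restriction of $F^*\alpha^*$ to $M\times\{Z\}$. Both terms are invariant under translation by $\exp(tZ)$. So the flow of $V$ is a continuous one-parameter group of distance-preserving maps of $M^*$. By the Myers--Steenrod theorem \cite{MS}, such maps are smooth and form a Lie transformation group. Thus $V$ is a smooth Killing field.
\end{proof}

\begin{teo}\label{action}
The action of $\Gamma$ on $N^*$ extends to a smooth, free, proper, isometric action of $\mathcal G:=\Gamma\exp\mz$. The Killing field generated by $z_i$ has constant length $|z_i|$.
\end{teo}

\begin{proof}
Let $V_i$ be the lift to $N^*$ of the Killing field attached to $z_i$. Its flow commutes with $\Gamma$, and at time $|z_i|$ it equals $\gamma_i:=\exp z_i$. By \eqref{double}, the orbit of $V_i$ from $o$ to $\gamma_io$ is the unique minimizing geodesic between these points. Every isometry commuting with $\Gamma$ therefore preserves $V_i$, and in particular the fields $V_i$ commute.

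The fields $|z_i|V_i$ thus define an action of $\exp\mz$ which commutes with $\Gamma$. It agrees with the deck action on $\Gamma_0$, since the $\gamma_i$ generate $\Gamma_0$. We obtain an action of $\mathcal G$. It is proper because $\Gamma$ acts properly and is cocompact in $\mathcal G$. It is free because $N$ has no non-trivial compact subgroup.
\end{proof}

\section{Conjugacy rigidity of $2$-step nilmanifolds}

In this section we identify the metric $g^*$. We use the horizontal geodesics to find the metric on the base and the curvature of the connection. Nearly horizontal geodesics then determine the connection, and central ones determine the metric on the fibres.

By Theorem \ref{action}, $N^*$ is a Riemannian submersion over the complete $n$-dimensional manifold $\mathcal B:=N^*/\exp\mz$. The group $\Lambda=\mathcal G/\exp\mz$ acts freely, properly and cocompactly on $\mathcal B$. We denote by $x(t)\in\mv$ and $x^*(t)\in\mathcal B$ the projections of $c(t)$ and $c^*(t)$.

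\begin{pro}\label{base}
There is a $\Lambda$-equivariant isometry $\psi:\mathcal B\to\mv$. If $c$ has velocity $X\in S(\mv)$, then $c^*$ is horizontal and $\psi(x^*(t))$ is a straight line with velocity $X$.
\end{pro}

\begin{proof}
Using a partition of unity, choose a continuous $\Lambda$-equivariant map $\psi_0:\mathcal B\to\mv$. By compactness of $SM$, the difference $\psi_0(x^*(t))-x(t)$ is uniformly bounded. Every geodesic of $\mathcal B$ lifts to a horizontal geodesic $c^*$, and $|x'|\leq1$. Hence there is a constant $C$ with
\[|\psi_0(o)-\psi_0(o')|\leq d_{\mathcal B}(o,o')+C\qquad\text{for all }o,o'\in\mathcal B.\]
For $X\in S(\mv)$ it follows that
\[\psi_X(o):=\inf_{o'\in\mathcal B}\big(\la X,\psi_0(o')\ra+d_{\mathcal B}(o,o')\big)\]
is a finite $1$-Lipschitz function, with $\psi_X(\lambda o)=\psi_X(o)+\la X,\lambda\ra$ for $\lambda\in\Lambda$.

The continuous function $\psi_X(x^*)-\la X,x\ra$ on $M\times\{X\}$ is non-increasing along the flow. As this flow preserves volume, the function is constant along orbits. So $x^*$ has unit speed, which means that $c^*$ is horizontal. Thus $F$ maps $M\times S(\mv)$ into the set of horizontal unit vectors of $M^*$. Both sets are closed connected manifolds of the same dimension, so this map is onto by invariance of domain.

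Consequently, for each unit vector $v$ of $\mathcal B$, the geodesic $c_v$ satisfies
\[\psi_0(c_v(t))-\psi_0(c_v(0))=tX(v)+O(1)\]
for some $X(v)\in S(\mv)$, uniformly in $v$. The function $X(v)$ is continuous, and it is invariant under $\Lambda$ and under the geodesic flow.

Let $e_1,\dots,e_n$ be an orthonormal basis of $\mv$ and put $\psi:=\sum\psi_{e_i}e_i$. This map is Lipschitz and equivariant, hence at bounded distance from $\psi_0$. We integrate with respect to the Liouville probability measure of $\mathcal B/\Lambda$. Since each $\psi_{e_i}$ is $1$-Lipschitz, $\int|{\rm d}\psi(v)|^2\leq1$. By invariance of the measure,
\[\int\la{\rm d}\psi(v),X(v)\ra=\lim_{t\to\infty}\frac1t\int\la\psi(c_v(t))-\psi(c_v(0)),X(v)\ra=1.\]
Therefore $\int|{\rm d}\psi(v)-X(v)|^2\leq0$. This gives $\psi(c_v(t))=\psi(c_v(0))+tX(v)$ for almost every $v$, and by continuity for every $v$. Any two points of $\mathcal B$ are joined by a minimizing geodesic, so $\psi$ preserves distances. Its image is open and closed, so it is onto, and it is smooth by \cite{MS}.
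\end{proof}

Both $N^*$ and $N$ are now principal $\exp\mz$-bundles over $\mv$. The $\mathcal G$-equivariant bundle isomorphisms between them are the sections of an affine bundle over $\mv/\Lambda$, so a smooth one exists. We use it to identify $N^*$ with $N$. For $X\in\mv$ and $U\in\mz$ we then have
\begin{equation}\label{KK}
g^*(X+U,X+U)=|X|^2+\kappa_x\big(U-\theta_x(X),\,U-\theta_x(X)\big).
\end{equation}
Here $\kappa_x$ is an inner product on $\mz$ and $\theta_x:\mv\to\mz$ is linear, and both are smooth and $\Lambda$-periodic in $x$. By Theorem \ref{action}, $\kappa_x(z_i,z_i)=|z_i|^2$.

Write $c^*(t)=c(t)\exp(A+B)$. Then $A$ and $B$ are continuous functions on $SM$, with values in $\mv$ and $\mz$ respectively. Let $X+Z$ be the velocity of $c$, and write the velocity of $c^*$ as $X^*+\theta(X^*)+Z^*$. Note that $|X^*|\leq1$. The group law gives the conjugacy equations
\begin{equation}\label{conj}
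A'=X^*-X,\qquad B'=Z^*-Z+\theta_{x^*}(X^*)+\tfrac12[A,X+X^*].
\end{equation}

\begin{lm}\label{horizontal}
On $M\times S(\mv)$ we have $A=A_0(X)$ for a continuous map $A_0:S(\mv)\to\mv$. The identification of $N^*$ with $N$ can be chosen so that $\theta$ is constant, and then $\theta(X)=[X,A_0(X)]$ for $X\in S(\mv)$.
\end{lm}

\begin{proof}
On $M\times\{X\}$ we have $X^*=X$ and $Z^*=Z=0$, by Proposition \ref{base}. So $A$ is flow-invariant there. By Green's theorem \cite{AGH}, the flow on $M\times\{X\}$ is minimal whenever $\R X$ is dense in $\mv/\Lambda$. Such $X$ are dense in $S(\mv)$, and the first assertion follows by continuity.

The second equation in \eqref{conj} now shows that
\[\int_0^t\big(\theta_{x+sX}(X)-[X,A_0(X)]\big)\,ds\]
is bounded, uniformly in $t$ and $x$. Write $\theta_x=\sum_\nu\hat\theta_\nu e^{{\rm i}\la\nu,x\ra}$ and take Fourier coefficients in $x$. We get $\hat\theta_0(X)=[X,A_0(X)]$, and $\hat\theta_\nu(X)=0$ whenever $\nu\neq0$ and $X\perp\nu$. So the $1$-form $\theta-\hat\theta_0$ is closed with mean zero. It therefore equals ${\rm d}\phi$ for a smooth periodic map $\phi:\mv\to\mz$. The diffeomorphism $p\mapsto p\exp\phi(x)$ commutes with $\mathcal G$. Pulling back $g^*$ by it replaces $\theta$ by $\hat\theta_0$, and changes neither $A$ nor $\kappa$.
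\end{proof}

For left-invariant $g^*$, the relation $\theta(X)=[X,A_0(X)]$ is the almost inner condition of \cite{EB,GM}. The mixed equation improves it as follows.

\begin{lm}\label{mixed}
There is $\eta\in\mv$ such that $\theta(X)=[X,\eta]$ for all $X\in\mv$.
\end{lm}

\begin{proof}
Put $f(X):=\la A_0(X),X\ra$ for $X\in S(\mv)$. Fix $Z\in\mz$, $X\in S(\mv)$ and $s>0$. For small $\varepsilon>0$, consider a geodesic with initial velocity $\delta X+\varepsilon Z$, where $\delta:=(1-\varepsilon^2|Z|^2)^{1/2}$. By \eqref{geo}, its horizontal velocity is $X_\varepsilon(t)=\delta e^{t\varepsilon j(Z)}X$. As $|X^*|\leq1$, we have $\la X^*-X_\varepsilon,X_\varepsilon\ra\leq\delta-\delta^2\leq\varepsilon^2|Z|^2$. Hence, by \eqref{conj},
\[\la A,X_\varepsilon\ra'\leq\varepsilon^2|Z|^2+\varepsilon\la A,j(Z)X_\varepsilon\ra.\]
We integrate over $[0,s/\varepsilon]$ and let $\varepsilon\to0$. The function $A$ is uniformly continuous, and $\la A_0(X),j(Z)X\ra=\la Z,\theta(X)\ra$ on $S(\mv)$ by Lemma \ref{horizontal}. We obtain
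\[f(e^{sj(Z)}X)-f(X)\leq\int_0^s\la Z,\theta(e^{\tau j(Z)}X)\ra\,d\tau.\]
Replacing $(Z,X)$ by $(-Z,e^{sj(Z)}X)$ gives the opposite inequality, so equality holds.

Multiply this equality by $X$ and average over $S(\mv)$. Let $\eta$ be $n$ times the average of $f(X)X$. The left hand side becomes $\frac1n(e^{-sj(Z)}\eta-\eta)$. Differentiating at $s=0$, we get $-j(Z)\eta=\theta^{\sf T}Z$. This says that $\la Z,\theta(X)\ra=\la Z,[X,\eta]\ra$ for all $Z$ and $X$.
\end{proof}

\begin{lm}\label{central}
For every $x$, the inner product $\kappa_x$ is the restriction of $g$ to $\mz$.
\end{lm}

\begin{proof}
Let $0\neq U\in\mz$, scaled so that $\max_x\kappa_x(U,U)=1$. The orbit of the Killing field $U$ through a point of maximal length is a unit speed geodesic $c^*$, with $X^*=0$ and $Z^*=U$. Along the corresponding geodesic $c$, equations \eqref{geo} and \eqref{conj} and the skew-symmetry of $j(Z)$ give
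\[\big(\la Z,B\ra+\tfrac12\la A,X\ra\big)'=\la Z,U\ra-|Z|^2-\tfrac12|X|^2.\]
The right hand side is constant, and the function on the left is bounded. Hence $\la Z,U\ra=\frac12(1+|Z|^2)$, which forces $|U|\geq1$. Thus $g-\kappa_x$ is positive semi-definite on $\mz$. Its quadratic form vanishes on the basis $z_1,\dots,z_m$, so it is zero.
\end{proof}

We can now assemble the main result.

\begin{teo}\label{main}
Let $(M,g)$ be a compact $2$-step nilmanifold with short fibres, and let $(M^*,g^*)$ be any closed Riemannian manifold. If their geodesic flows are $C^1$-conjugate, then $(M^*,g^*)$ is isometric to $(M,g)$. The isometry can be chosen to induce the same isomorphism of fundamental groups as the conjugacy.
\end{teo}

\begin{proof}
By \eqref{KK} and Lemmas \ref{horizontal}, \ref{mixed} and \ref{central}, there is a $\Gamma$-equivariant identification of $N^*$ with $N$ under which
\[g^*(X+U,X+U)=|X|^2+|U-[X,\eta]|^2.\]
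The right translation by $\exp\eta$ commutes with $\Gamma$, and its differential is $X+U\mapsto X+U+[X,\eta]$. It is therefore an isometry from $g$ to $g^*$.
\end{proof}

Call a manifold \emph{$C^1$-conjugacy rigid} if it is isometric to every closed Riemannian manifold with $C^1$-conjugate geodesic flow.

\begin{cor}
Let $M=\Gamma\backslash N$ be any compact $2$-step nilmanifold.
\begin{enumerate}
\item The $C^1$-conjugacy rigid metrics on $M$ include a non-empty open set of left-invariant metrics.
\item For every left-invariant metric $g$, the manifold $(M,g)$ is a finite Riemannian cover of a $C^1$-conjugacy rigid nilmanifold.
\end{enumerate}
\end{cor}

\begin{proof}
The condition in Definition \ref{short} is open. Multiplying $g|_\mz$ by $t>0$ multiplies each $j(z_i)$ by $t$, which proves (1). For (2), replace $\Gamma$ by the lattice $\Gamma\exp(\frac1k\log\Gamma_0)$, with $k$ a large integer. This replaces each $z_i$ by $z_i/k$.
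\end{proof}

\begin{ex}
Give the Heisenberg Lie algebra the metric for which the usual basis, with $[x_i,y_i]=z$, is orthonormal. Let $\Gamma$ be generated by the exponentials of the basis vectors. Then $\|j(z)\|=1$, so the standard Heisenberg manifolds of all dimensions are $C^1$-conjugacy rigid. The same holds for the free $2$-step nilpotent groups with their standard lattices and metrics. For groups of Heisenberg type one has $\|j(z)\|=|z|$, so it suffices that $\log\Gamma_0$ has a basis of vectors shorter than $\pi$. A $3$-dimensional nilmanifold with fibre length $\ell$, base area $\mathcal A$ and Euler number $\pm k$, $k\geq1$, has short fibres exactly when $k\ell^2<\pi\mathcal A$.
\end{ex}

\begin{remark}
Theorem \ref{main} does not settle the problem for all $2$-step nilmanifolds. When the fibres are long, the central geodesics have conjugate points within one period, and the proofs of Lemmas \ref{diffeo} and \ref{nominus} break down. We do not know whether rigidity among all Riemannian manifolds persists in that range. Nor do we know whether the theorem holds for $C^0$-conjugacies, since differentiability is used both in Theorem \ref{volume} and in the comparison of Jacobi fields.
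\end{remark}

\end{document}
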